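\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\title[The large volume cusp]{The large volume cusp in\\ spaces of stability conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\defn}[1]{\emph{#1}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\im}{\mathrm{im}\,}
\newcommand{\re}{\mathrm{re}\,}
\newcommand{\cat}[1]{\mathcal{#1}}
\newcommand{\mor}[2]{\mathrm{Hom}(#1,#2)}
\newcommand{\stab}[1]{\mathrm{Stab}(#1)}
\newcommand{\stabd}[1]{\mathrm{Stab}^\dagger(#1)}

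\begin{document}

\maketitle

\section{Introduction}

The numerical stability conditions on a smooth complex projective variety $X$ form a complex manifold $\stab{X}$. It carries a natural metric, which Woolf \cite{Woolf} proved to be complete. Mirror symmetry predicts that $\stab{X}$ has a distinguished end, the large volume limit, around which the monodromy is given by tensoring with line bundles. Li \cite{Li} has recently constructed stability conditions of large volume on every $X$. We show that the large volume limit is unique, and that it can be recognised using the metric.

Fix an ample and globally generated line bundle $L$, and call a stability condition $\epsilon$-thin if tensoring with $L$ moves it a distance less than $\epsilon$. We prove that there is a constant $\epsilon_n>0$, depending only on $n=\dim X$, such that all $\epsilon_n$-thin stability conditions lie in a single component of $\stab{X}$ and are determined, up to even shift, by their central charges. Up to a bounded change in $\epsilon$, the $\epsilon$-thin stability conditions form a contractible cusp
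$$
\C\times\{(z,w)\in \C\times\C^{r-2}\ |\ \im z>\Phi(w)\},
$$
where $r=\dim\stab{X}$ and $\Phi$ is a real-valued function. At any point of the cusp the objects of least mass are the shifted skyscraper sheaves. So essentially different presentations of a category as the derived category of a variety give disjoint cusps. This parallels the description of the cusps of a hyperbolic manifold by the Margulis lemma.

For curves and surfaces the large volume limit is singled out by asking that the skyscraper sheaves be stable of the same phase. These `geometric' stability conditions form a contractible set \cite{BridgelandK3,Dell,Rekuski}. In higher dimensions this fails. Nordskova \cite{Nordskova} showed that the space of stability conditions on a very general quintic threefold has infinitely many components, and Ouchi and Yoshida \cite{OY} that many of them contain geometric stability conditions. To our knowledge the distinguished component has therefore so far been specified only by means of Li's construction \cite{Li,LLL,Cheng}. Uniqueness for a given central charge was known for products of curves of positive genus \cite{LMPSZ}, and existence with the expected large volume central charges for threefolds with trivial canonical bundle \cite{OpenAI}. We use Li's construction only to know that thin stability conditions exist. We do not determine the topology of $\stab{X}$ away from the cusp, which is not known even for all surfaces; see \cite{DV}.

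The paper is arranged as follows. In \S\ref{preliminaries} we collect what we need about the metric. Section \ref{uniqueness} contains the proof that a stability condition for which $L$ raises phases by at most $1$ is determined by its central charge, Theorem \ref{uniqueness theorem}. In \S\ref{masses} we prove a Bertini-type inequality for masses, and use it to identify the lightest objects and to show that thinness does not depend on $L$.

Section \ref{cusp} contains the main results, the description of the cusp in Theorem \ref{cusp theorem} and the uniqueness of the large volume limit in Theorem \ref{limit theorem}. The key step is Proposition \ref{flow}, which says that the volume of a thin stability condition can be increased indefinitely. It combines the completeness of the metric with a Schwarz lemma for families of stability conditions. Some examples are discussed in \S\ref{examples}. In \S\ref{equivalences} we deduce that the distinguished component is the only one on which $L$ has translation length zero, and that distinct cusps are disjoint.

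\section{Stability conditions}
\label{preliminaries}

Throughout, $X$ is a connected smooth complex projective variety of dimension $n\geq 1$ and $D(X)$ is its coherent bounded derived category. Tensor products and duals are derived. Let $\Lambda$ be the numerical Grothendieck group, and $r\geq 2$ its rank. It is a ring in which the classes of rank zero are nilpotent, and the pairing $(u,v)\mapsto\chi(uv)$ is non-degenerate. The skyscraper sheaves $\O_x$ all have the same class $p\in\Lambda$. We write $V=\mor{\Lambda}{\C}$.

By a \defn{stability condition} we mean a pair $\sigma=(Z_\sigma,\cat{P}_\sigma)$ on $D(X)$ as in \cite[Definition 1.1]{Bridgeland}, with central charge $Z_\sigma\in V$. For now we impose no finiteness condition. If $E\neq 0$ has Harder--Narasimhan factors $A_1,\ldots,A_k$, in order of decreasing phase, then $\varphi^+_\sigma(E)$ and $\varphi^-_\sigma(E)$ are the phases of $A_1$ and $A_k$, and $m_\sigma(E)=\sum_i|Z_\sigma(A_i)|$ is the \defn{mass}. For an interval $I$ the subcategory $\cat{P}_\sigma(I)$ consists of the objects whose factors have phases in $I$. We omit $\sigma$ when it is understood. The metric, which may take the value $\infty$, is
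$$
d(\sigma,\tau)=\sup_{E\neq 0}\max\left\{|\varphi^-_\sigma(E)-\varphi^-_\tau(E)|,\ |\varphi^+_\sigma(E)-\varphi^+_\tau(E)|,\ \left|\log\frac{m_\sigma(E)}{m_\tau(E)}\right|\right\}.
$$
Autoequivalences act by isometries. They commute with the isometric action of $\C$ which translates phases and rescales masses. For $W\in V$ set
$$
\|W\|_\sigma=\sup_{A\ \mathrm{semistable}}\frac{|W(A)|}{|Z_\sigma(A)|}=\sup_{E\neq 0}\frac{|W(E)|}{m_\sigma(E)},
$$
so that $\|W\|_\tau\leq e^{d(\sigma,\tau)}\|W\|_\sigma$. If $\|W\|_\sigma$ is finite for every $W\in V$ then $\sigma$ has the \defn{support property}. We write $\stab{X}$ for the space of stability conditions with this property. It is the union of the full components of the space of locally-finite ones \cite[Appendix B]{BM}. We use three facts about it:
\begin{enumerate}
\item the map $\stab{X}\to V$, $\sigma\mapsto Z_\sigma$, is a local homeomorphism \cite[Theorem 1.2]{Bridgeland};
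\item if $Z_\sigma=Z_\tau$ and $d(\sigma,\tau)<1$ then $\sigma=\tau$ \cite[Lemma 6.4]{Bridgeland};
\item each component of $\stab{X}$ is complete \cite[\S3]{Woolf}.
\end{enumerate}
The next three lemmas are essentially well known; for the first see \cite{Ikeda}. We include the short proofs.

\begin{lemma}
\label{triangle}
If $E\to F\to G\to E[1]$ is an exact triangle then $m(F)\leq m(E)+m(G)$ for any stability condition.
\end{lemma}
\begin{proof}
Let $H_t$ be the cohomological functor with values in the heart $\cat{P}(t,t+1]$. The function $\theta_t=\im(e^{-i\pi t}Z)$ is additive and non-negative on this heart, so $\theta_t(H_tF)\leq\theta_t(H_tE)+\theta_t(H_tG)$. Now integrate, using $m(E)=\frac{\pi}{2}\int_\R\theta_t(H_tE)\,dt$.
\end{proof}

\begin{lemma}
\label{variation}
Let $\sigma_t$, for $0\leq t\leq T$, be a smooth path in $\stab{X}$ with central charges $Z_t$, and let $E\neq 0$.
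\begin{enumerate}
\item If $\|\dot Z_t\|_{\sigma_t}\leq v$ for all $t$ then $d(\sigma_0,\sigma_T)\leq vT$.
\item If $\re(\dot Z_t(A)/Z_t(A))\geq -v$ for all $t$ and all $\sigma_t$-semistable $A$ then $m_{\sigma_T}(E)\geq e^{-vT}m_{\sigma_0}(E)$.
\end{enumerate}
Moreover $\varphi^+(E)$ and $-\varphi^-(E)$ are subharmonic along any holomorphic curve in $\stab{X}$.
\end{lemma}
\begin{proof}
Let $A_1,\ldots,A_k$ be the $\sigma$-semistable factors of $E$. For $\tau$ near $\sigma$ the Harder--Narasimhan $\tau$-filtration of $E$ is the concatenation of those of the $A_i$. Hence
$$
m_\tau(E)\geq\sum_i|Z_\tau(A_i)|,\qquad \varphi^+_\tau(E)\geq\frac1\pi\arg Z_\tau(A_1),\qquad \varphi^-_\tau(E)\leq\frac1\pi\arg Z_\tau(A_k),
$$
where the arguments vary continuously and all three are equalities at $\tau=\sigma$. Under the hypothesis of (2) it follows that the lower right derivative of the continuous function $\log m_{\sigma_t}(E)$ is everywhere at least $-v$, which proves (2). Under the hypothesis of (1) the same holds for $\log m(E)$, $\varphi^+(E)$ and $-\varphi^-(E)$, along both the path and its reverse, which proves (1). Finally, a continuous function which has a local harmonic minorant touching it at each point is subharmonic.
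\end{proof}

Suppose a smooth path $Z_t$ in $V$ has been lifted to $\stab{X}$ over $[0,T)$ and that $\|\dot Z_t\|_{\sigma_t}$ is bounded there. Then the lift converges as $t\to T$, by Lemma \ref{variation} and completeness, and so it extends past $T$. We use this repeatedly.

\begin{lemma}
\label{deformation}
Let $\sigma\in\stab{X}$ and let $Z_t$, for $0\leq t\leq 1$, be a smooth path in $V$ with $Z_0=Z_\sigma$ and $\|\dot Z_t\|_\sigma\leq u\leq 1/4$. Then it lifts to a path $\sigma_t$ starting at $\sigma$, and $d(\sigma,\sigma_t)\leq 2u$.
\end{lemma}
\begin{proof}
As long as the lift exists and $d(\sigma,\sigma_t)\leq 1/2$ we have $\|\dot Z_t\|_{\sigma_t}\leq e^{1/2}u$. Hence $d(\sigma,\sigma_t)\leq e^{1/2}u<1/2$, and the lift continues.
\end{proof}

For a line bundle $M$ let $M\sigma$ be the image of $\sigma$ under the autoequivalence $-\otimes M$, and set
$$
\ell_M(\sigma)=d(\sigma,M\sigma).
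$$
This function is invariant under $\C$ and under tensoring by line bundles, and it satisfies $\ell_M(\tau)\leq\ell_M(\sigma)+2d(\sigma,\tau)$. We need the following form of Li's existence theorem.

\begin{theorem}[{\cite{Li}, see also \cite[\S2]{CF}}]
\label{Li theorem}
If $M$ is very ample and $\epsilon>0$ then there is a stability condition $\sigma$ with $\ell_M(\sigma)<\epsilon$.
\end{theorem}

We recall how this is contained in the construction. Let $\imath:X\to\P^N$ be the embedding given by $M$, and write $\P^N$ as a quotient $\pi:A\to\P^N$ of a power $A$ of an elliptic curve. On $A$ there is a family of stability conditions $\tau_z$, with parameter $z$ in the upper half-plane, on which $\pi^*\O(1)$ acts by $z\mapsto z+1$. Li shows that for $\im z\gg 0$ the functor $\pi^*\imath_*$ induces from $\tau_z$ a stability condition $\sigma$ on $X$. The functor then preserves Harder--Narasimhan filtrations, phases and masses, so $\ell_M(\sigma)\leq d(\tau_z,\tau_{z+1})$. This distance is bounded by a multiple of the hyperbolic distance from $z$ to $z+1$, which tends to zero as $\im z\to\infty$.

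From now on we fix an ample and globally generated line bundle $L$, and write $\ell=\ell_L$. A stability condition is \defn{$\epsilon$-thin} if $\ell(\sigma)<\epsilon$, and $T(\epsilon)$ denotes the set of these.

\section{Uniqueness of stability conditions}
\label{uniqueness}

Say that a stability condition is \defn{adapted} if
$$
\varphi^+(E\otimes L)\leq\varphi^+(E)+1
$$
for every $E\neq 0$. This holds whenever $\ell(\sigma)\leq 1$. It is the condition under which a stability condition restricts to divisors in $|L|$, see Polishchuk \cite{Polishchuk}, and it plays a central part in \cite{Li}. We prove that adapted stability conditions are determined by their central charges. The proof is an induction along a flag of divisors, but we will not need to construct the restricted stability conditions.

A section $s$ of $L$ \defn{kills} an object $E$ if the morphism $s:E\otimes L^{-1}\to E$ is zero. In that case $E$ is supported on the zero locus of $s$, and $s$ also kills $E\otimes F$ for any $F$.

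\begin{lemma}
\label{adapted}
Let $\sigma$ be adapted, and let $s\neq 0$ be a section of $L$ with divisor $D$.
\begin{enumerate}
\item If $E\in\cat{P}[a,b]$ then $E\otimes L$ and $E\otimes\O_D$ are in $\cat{P}[a,b+1]$.
\item If $s$ kills $E$ then it kills the Harder--Narasimhan truncations of $E$, and hence its semistable factors.
\end{enumerate}
\end{lemma}
\begin{proof}
If $\varphi^+(F)<\varphi^-(E)-1$ then $\mor{E\otimes L^{-1}}{F}=\mor{E}{F\otimes L}=0$. Hence $\varphi^-(E\otimes L^{-1})\geq\varphi^-(E)-1$. The Koszul complex of $n+1$ sections with no common zero shows that $E\otimes L$ is an iterated extension of the objects $E\otimes L^{-j}[j]$ for $0\leq j\leq n$. So $\varphi^-(E\otimes L)\geq\varphi^-(E)$ for all $E$, and by adjunction again $\varphi^+(E\otimes L^{-1})\leq\varphi^+(E)$. Since $E\otimes\O_D$ is an extension of $E\otimes L^{-1}[1]$ by $E$ this proves (1).

For (2) take a triangle $E'\to E\to E''\to E'[1]$ with $E'\in\cat{P}(t,\infty)$ and $E''\in\cat{P}(-\infty,t]$. As $s$ kills $E$, the morphism $s:E'\otimes L^{-1}\to E'$ factors through $E''[-1]$, and $s:E''\otimes L^{-1}\to E''$ factors through $E'\otimes L^{-1}[1]$. Both vanish because $\mor{E'}{E''\otimes L[-1]}=0$.
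\end{proof}

\begin{lemma}
\label{points}
If $\sigma$ is adapted then the skyscraper sheaves are semistable and all have the same phase.
\end{lemma}
\begin{proof}
The sections of $L$ vanishing at $x$ have finitely many common zeros, so by Lemma \ref{adapted} the semistable factors of $\O_x$ have finite support. Their summands supported at $x$ are semistable, so have no self-extensions of negative degree. There is a nonzero morphism between any two nonzero sheaves supported at $x$, in particular from the highest to the lowest cohomology sheaf of such a summand. Hence each summand is a shifted sheaf. Let $T[j]$ and $T'[k]$ be the summands at $x$ of the first and last factors. The nonzero morphisms $T[j]\to\O_x$ and $\O_x\to T'[k]$ show that $j\leq 0\leq k$. Since $\mor{T}{T'}\neq 0$,
$$
\varphi^+(\O_x)\leq\varphi(T)\leq\varphi(T')\leq\varphi^-(\O_x).
$$
So $\O_x$ is semistable, of phase $\psi(x)$ say. It follows that the Harder--Narasimhan filtration of any complex supported at $x$ is its filtration by cohomology sheaves.

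The function $\psi$ is constant modulo $2$ because $Z(\O_x)$ is constant. Choose $n+1$ sections of $L$ defining a finite morphism $X\to\P^n$, and let $C$ be the preimage of a line. It is a connected curve \cite[Theorem 3.3.3]{Lazarsfeld}, and any two points of $X$ lie on such a curve. It therefore suffices to show that $\psi$ varies by at most $1$ on each irreducible component $C'$ of $C$.

By Lemma \ref{adapted} the semistable factors of $\O_{C'}$ are supported on $C$. One of them, say $E$ of phase $t$, has a cohomology sheaf $H^a(E)$ whose support contains $C'$. Given $x\in C'$ choose $D\in|L|$ containing $x$ and meeting $C$ in a finite set. Then $E\otimes\O_D$ has finite support and lies in $\cat{P}[t,t+1]$. By Nakayama's lemma its cohomology sheaf in degree $a$ is nonzero at $x$. Therefore $\psi(x)-a\in[t,t+1]$.
\end{proof}

Let $(D^{\leq 0},D^{\geq 0})$ be the standard $t$-structure. The next lemma is a version of \cite[Lemma 10.1]{BridgelandK3}.

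\begin{lemma}
\label{amplitude}
Suppose that the skyscraper sheaves are $\sigma$-semistable of phase $1$, and let $k\in\Z$. Then $\cat{P}_\sigma(k,\infty)\subset D^{\leq -k}$, and any $E\in\cat{P}_\sigma(-\infty,k+1)$ satisfies $E\in D^{\geq 1-n-k}$ and $E^\vee\in D^{\leq n+k-1}$. If $\tau$ is another such stability condition then $|\varphi^\pm_\sigma(E)-\varphi^\pm_\tau(E)|\leq n$ for all $E\neq 0$.
\end{lemma}
\begin{proof}
If $E\in\cat{P}_\sigma(k,\infty)$ then $\mor{E}{\O_x[i]}=0$ for all $x$ and all $i<k$, so $E\in D^{\leq -k}$. If $E\in\cat{P}_\sigma(-\infty,k+1)$ then $\mor{\O_x[i]}{E}=0$ for $i\geq k$. By Serre duality $\mor{E}{\O_x[j]}=0$ for $j\geq n+k$, so $E$ is locally a complex of vector bundles in degrees $\geq 1-n-k$. It follows that there are no nonzero morphisms from $\cat{P}_\sigma(k,\infty)$ to $\cat{P}_\tau(-\infty,k-n+1)$, and hence none from $\cat{P}_\sigma[t,\infty)$ to $\cat{P}_\tau(-\infty,t-n)$ for any $t\in\R$. The same holds with $\sigma$ and $\tau$ exchanged, which gives the last statement.
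\end{proof}

\begin{theorem}
\label{uniqueness theorem}
Two adapted stability conditions with the same central charge differ by an even shift.
\end{theorem}
\begin{proof}
Call them $\sigma$ and $\tau$. By Lemma \ref{points}, after applying an even shift to $\tau$ and the same element of $\C$ to both, we may assume that the skyscraper sheaves have phase $1$ for each. We show that $\sigma=\tau$. Choose sections $s_1,\ldots,s_n$ of $L$ with finitely many common zeros, and let $\cat{S}_j$ be the class of objects killed by $s_1,\ldots,s_j$. By Lemma \ref{adapted} it is closed under truncation for both $\sigma$ and $\tau$. We prove by descending induction on $j$ that the two Harder--Narasimhan filtrations of any object of $\cat{S}_j$ agree. This holds for $j=n$, since objects of $\cat{S}_n$ have finite support, and the case $j=0$ is the theorem.

Assume it holds for $j+1$. We claim that for $E,F\in\cat{S}_j$ and $t\in\R$
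\begin{equation}
\label{vanishing}
F\in\cat{P}_\tau(t+1,\infty)\ \textrm{ and }\ E\in\cat{P}_\sigma(-\infty,t]\quad\Longrightarrow\quad\mor{F}{E}=0.
\end{equation}
Let $D$ be the divisor of $s_{j+1}$, and for $i\geq 1$ consider the triangle
$$
F\otimes L^i\otimes\O_D[-1]\to F\otimes L^{i-1}\to F\otimes L^i\to F\otimes L^i\otimes\O_D.
$$
Its first term is in $\cat{S}_{j+1}$, and in $\cat{P}_\tau(t,\infty)$ by Lemma \ref{adapted}. By induction it is in $\cat{P}_\sigma(t,\infty)$, and so has no nonzero morphisms to $E$. Hence $\mor{F\otimes L^i}{E}\to\mor{F}{E}$ is surjective for every $i\geq 1$. On the other hand Lemma \ref{amplitude}, with $k=\lfloor t\rfloor$, shows that $E^\vee\otimes F\in D^{\leq n-1}$. By Serre duality and Serre vanishing
$$
\mor{F\otimes L^i}{E}\cong H^n(X,E^\vee\otimes F\otimes\omega_X\otimes L^i)^*=0
$$
for $i\gg 0$. This proves (\ref{vanishing}). It also holds with $\sigma$ and $\tau$ exchanged. Applying both versions to first and last semistable factors gives
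\begin{equation}
\label{distance one}
|\varphi^\pm_\sigma(E)-\varphi^\pm_\tau(E)|\leq 1\qquad\textrm{for all }0\neq E\in\cat{S}_j.
\end{equation}

We finish with an argument from \cite[Proposition 4.2]{CP} and \cite{FLZ}, which uses only truncations and so can be run inside $\cat{S}_j$. Let $E\in\cat{S}_j\cap\cat{P}_\sigma(t,t+1]$, so that $E\in\cat{P}_\tau(t-1,t+2]$. Take a triangle $E'\to E\to E''\to E'[1]$ with $E'\in\cat{P}_\tau(t+1,t+2]$ and $E''\in\cat{P}_\tau(-\infty,t+1]$. By (\ref{distance one}) we have $E'\in\cat{P}_\sigma(t,\infty)$ and $E''[-1]\in\cat{P}_\sigma(-\infty,t+1]$, whence $E'\in\cat{P}_\sigma(t,t+1]$. If $E'$ were nonzero its central charge would lie in two disjoint half-planes. So $E'=0$. In the same way the truncation of $E$ in $\cat{P}_\tau(t-1,t]$ lies in $\cat{P}_\sigma(t,t+1]$, and so vanishes. Thus $\cat{S}_j\cap\cat{P}_\sigma(t,t+1]\subset\cat{P}_\tau(t,t+1]$ for every $t$. Hence the $\sigma$-semistable objects of $\cat{S}_j$ are $\tau$-semistable of the same phase, which completes the induction.
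\end{proof}

\section{Masses of objects}
\label{masses}

At large volume the restriction of an object to a general divisor should be much lighter than the object itself. We show that this follows from thinness, with a constant depending only on the dimension.

\begin{lemma}
\label{bertini}
Let $D_1,\ldots,D_N\in|L^c|$ be divisors, no $n+1$ of which have a common point. If $\ell(\sigma)\leq 1/cN$ then for every object $E$
$$
\sum_{i=1}^N m(E\otimes\O_{D_i})\leq 14^n\,m(E).
$$
\end{lemma}
\begin{proof}
We show by induction on $q$ that the sum is at most $14^q\,m(E)$ for any object $E$ and any family of at most $N$ divisors in $|L^c|$, no $q+1$ of which have a common point in the support of $E$. When $q=0$ the sum is zero.

Let $q\geq 1$ and $B=14^{q-1}$. For a set $J$ of indices write $E_J=E\otimes\bigotimes_{i\in J}\O_{D_i}$, and put $a_j=\sum_{|J|=j}m(E_J)$. When $J\neq\emptyset$ the inductive hypothesis applies to $E_J$ and the divisors $D_i$ with $i\notin J$. Summing over all $J$ of size $j-1$ gives $ja_j\leq Ba_{j-1}$ for $j\geq 2$. Hence $a_j\leq B^{j-1}a_1/j!$.

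Each $\O(-D_i)$ is the shifted cone of $\O\to\O_{D_i}$. Tensoring these together for $i$ in a set $I$, we see that $E\otimes L^{-c|I|}$ has a filtration whose factors are $\bigoplus_{J\subset I,\,|J|=j}E_J[-j]$ for $j\geq 0$. Its mass is at most $e\,m(E)$ because $c|I|\ell(\sigma)\leq 1$. By Lemma \ref{triangle} the mass of one factor is bounded by the mass of the whole plus those of the other factors, so
$$
\sum_{i\in I}m(E\otimes\O_{D_i})\leq(1+e)\,m(E)+\sum_{J\subset I,\ |J|\geq 2}m(E_J).
$$
Average this over random sets $I$ which contain each index independently with probability $1/B$. We obtain
$$
\frac{a_1}{B}\leq(1+e)\,m(E)+\sum_{j\geq 2}\frac{a_j}{B^j}\leq(1+e)\,m(E)+(e-2)\frac{a_1}{B}.
$$
Since $(1+e)/(3-e)<14$ it follows that $a_1\leq 14^q\,m(E)$.
\end{proof}

\begin{proposition}
\label{systole}
If $\ell(\sigma)\leq 1/(2\cdot 14^n)$ then the nonzero objects of least mass are precisely the shifts of skyscraper sheaves. In particular the skyscraper sheaves are stable, all of the same phase.
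\end{proposition}
\begin{proof}
By Lemma \ref{points} the mass of a complex with finite support is $|Z(p)|$ times the total length of its cohomology sheaves. Suppose the support of $E$ has dimension $k\geq 1$. Apply Lemma \ref{bertini} to $2\cdot 14^n$ general divisors in $|L|$. For one of them, $D$ say, $m(E\otimes\O_D)\leq m(E)/2$. As $L$ is ample and $D$ is general, $E\otimes\O_D$ is nonzero and has support of dimension $k-1$. By induction $m(E)\geq 2^k|Z(p)|$. Finally, a proper nonzero subobject of $\O_x$ of the same phase would have smaller mass.
\end{proof}

For $\xi\in\Lambda\otimes\C$ we write $Z\circ\xi$ for the functional $v\mapsto Z(\xi v)$.

\begin{proposition}
\label{rank zero}
For each $\xi\in\Lambda\otimes\C$ of rank zero there is a constant $C_\xi$, independent of $\sigma$, such that
$$
\|Z_\sigma\circ\xi\|_\sigma\leq C_\xi\,\epsilon\qquad\textrm{whenever }\ell(\sigma)\leq\epsilon\leq 1.
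$$
If $\ell(\sigma)\leq 1$ then every $W\in V$ with $W(p)=0$ is of the form $Z_\sigma\circ\xi$ for such a $\xi$, and $\sigma$ has the support property.
\end{proposition}
\begin{proof}
Consider the objects $G$ for which there is a constant $C$ with $m_\sigma(E\otimes G)\leq Cm_\sigma(E)$ for all $E$ and all $\sigma$ with $\ell(\sigma)\leq 1$. By Lemma \ref{triangle} they form a thick subcategory. It contains the powers of $L$, so it is the whole of $D(X)$ by \cite[Theorem 4]{Orlov}.

Since $[L]-1$ is nilpotent, the classes of globally generated vector bundles span $\Lambda$. So we may assume that $\xi=[F]-k[\O]$, where $F$ is a globally generated bundle of rank $k$. Let $C$ be a constant as above for $F$, and choose $c\geq 1$ so that $L^c\otimes\det F^{-1}$ is globally generated. When $\epsilon>1/c$ the bound $\|Z\circ\xi\|\leq C+k$ suffices, so suppose $0<\epsilon\leq 1/c$ and let $N=\lfloor 1/c\epsilon\rfloor$.

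Given any finite subset of $X$ we can find a morphism $u:\O^k\to F$ and a section $t$ of $L^c\otimes\det F^{-1}$ such that the section $t\det u$ of $L^c$ vanishes nowhere on that subset. Hence we can inductively choose pairs $(u_i,t_i)$, for $1\leq i\leq N$, so that no $n+1$ of the divisors $D_i$ of the sections $t_i\det u_i$ have a common point. Each $u_i$ is injective, and its cokernel $G_i$ has class $\xi$. Moreover $G_i$ is annihilated by $\det u_i$, so it is a direct summand of $G_i\otimes\O_{D_i}$. Therefore
$$
|Z(\xi[E])|\leq m(E\otimes G_i)\leq m(E\otimes\O_{D_i}\otimes G_i)\leq(C+k)\,m(E\otimes\O_{D_i}).
$$
Averaging over $i$ and using Lemma \ref{bertini} gives $\|Z\circ\xi\|\leq 14^n(C+k)/N$, and $1/N\leq 2c\epsilon$.

For the last statement write $Z(v)=\chi(\gamma v)$ with $\gamma\in\Lambda\otimes\C$. The rank of $\gamma$ is $Z(p)$, which is nonzero by Lemma \ref{points}. So $\gamma$ is a unit, and every $W\in V$ is $Z\circ\xi$ for some $\xi$, whose rank is $W(p)/Z(p)$. By the first part $\|W\|$ is finite.
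\end{proof}

In particular $T(\epsilon)$ is an open subset of $\stab{X}$ for $\epsilon\leq 1$.

\begin{corollary}
\label{other bundles}
For each line bundle $M$ there is a constant $C_M$ such that, for all sufficiently small $\epsilon$, if $\ell(\sigma)\leq\epsilon$ then $\ell_M(\sigma)\leq C_M\epsilon$. Moreover $T(\epsilon)\neq\emptyset$ for every $\epsilon>0$.
\end{corollary}
\begin{proof}
The central charge of $M\sigma$ is $Z_\sigma+Z_\sigma\circ\xi$, where $\xi=[M^{-1}]-1$ has rank zero. By Proposition \ref{rank zero} and Lemma \ref{deformation} there is a stability condition $\tau$ with this central charge and $d(\sigma,\tau)\leq 2C_\xi\epsilon$. For small $\epsilon$ both $\tau$ and $M\sigma$ are adapted, and the phases which they give to the skyscraper sheaves differ by less than $2$. So $\tau=M\sigma$ by Theorem \ref{uniqueness theorem}, and the first statement follows. Applying it with a very ample bundle in place of $L$, and $L$ in place of $M$, we deduce the second from Theorem \ref{Li theorem}.
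\end{proof}

\section{The cusp}
\label{cusp}

Let $H$ be the logarithm of the unipotent operator $-\otimes L$ on $\Lambda\otimes\Q$. Under the Chern character it is multiplication by $c_1(L)$, so $H^{n+1}=0$ and $Hp=0$. The central charge of $L\sigma$ is $Z_\sigma\circ e^{-H}$.

An \defn{orbit} over a connected subset $S\subset\C$ is a continuous map $S\to\stab{X}$, $z\mapsto\sigma_z$, with central charges $W\circ e^{-zH}$ for some fixed $W\in V$. Orbits are the integral curves of the holomorphic vector field $-Z_\sigma\circ H$ on $\stab{X}$, and two orbits over $S$ which agree at one point are equal. An orbit over a horizontal strip or half-plane is \defn{periodic} if $\sigma_{z+1}=L\sigma_z$. Increasing $\im z$ corresponds to increasing the volume. We show that every sufficiently thin stability condition lies on a periodic orbit over a half-plane.

It is convenient to measure thinness infinitesimally. For $\sigma\in\stab{X}$ set
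$$
\nu(\sigma)=\max_{1\leq j\leq n}\left\|Z_\sigma\circ H^j/j!\right\|_\sigma^{1/j}.
$$
This function is continuous and $\nu(L\sigma)=\nu(\sigma)$. It bounds the speed $\|Z_\sigma\circ H\|_\sigma$ of an orbit. Say that $\sigma$ is \defn{small} if $\ell(\sigma)<1/2$ and $\nu(\sigma)<1/16$.

\begin{lemma}
\label{comparison}
There is a constant $C_1$, depending only on $n$, such that $\nu(\sigma)\leq C_1\epsilon$ whenever $\ell(\sigma)\leq\epsilon\leq 1/n$. Conversely, if $\sigma$ is small then there is an orbit over $[0,1]$ from $\sigma$ to $L\sigma$, and $\ell(\sigma)\leq 4\nu(\sigma)$.
\end{lemma}
\begin{proof}
We may assume $\epsilon>0$. Let $h=\lfloor 1/n\epsilon\rfloor\geq 1/2n\epsilon$. The polynomial $x\mapsto Z(e^{xhH}[E])$ has degree at most $n$. At $x=0,1,\ldots,n$ its modulus is at most $m(E\otimes L^{xh})\leq e\,m(E)$. By Lagrange interpolation its coefficients $h^jZ(H^j[E])/j!$ are bounded by $m(E)$ times a constant depending only on $n$. This proves the first statement.

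Now let $\sigma$ be small. The derivative of the path $Z\circ e^{-sH}$, for $0\leq s\leq 1$, has $\sigma$-norm at most $\sum_j j\nu(\sigma)^j\leq 2\nu(\sigma)$. By Lemma \ref{deformation} the path lifts, and $d(\sigma,\sigma_1)\leq 4\nu(\sigma)<1/4$. So $\sigma_1$ and $L\sigma$ have the same central charge and are at distance less than $1$. Hence they are equal.
\end{proof}

In particular $\ell<1/4$ at any small stability condition. So by continuity a path which starts at a small stability condition, and along which $\nu<1/16$, consists of small stability conditions.

The next result is a Schwarz lemma. Its proof uses Brody's rescaling argument \cite{Brody}.

\begin{proposition}
\label{schwarz}
There is a constant $R$, depending only on $n$, with the following property. Let $\sigma_z$ be a periodic orbit over the strip $a\leq\im z\leq b$, and suppose that for each $z$ the skyscraper sheaves are $\sigma_z$-semistable of a common phase. Then
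$$
\nu(\sigma_z)\min\{\im z-a,\ b-\im z\}\leq R.
$$
\end{proposition}
\begin{proof}
The left hand side is continuous and periodic, so it attains its maximum $M$ at some point $z_1$. We may assume $M>2$. Put $\nu_1=\nu(\sigma_{z_1})$ and $\tau_w=\sigma_{z_1+w/\nu_1}$ for $|w|\leq M/2$. The point $z_1+w/\nu_1$ is at least half as far from the boundary of the strip as $z_1$ is, so $\nu(\tau_w)\leq 2\nu_1$. Hence $d(\tau_0,\tau_w)\leq 2|w|$ by Lemma \ref{variation}. By the definition of $\nu_1$ there is a $\tau_0$-semistable object $E$, of phase $t$ say, such that the polynomial
$$
f(w)=\frac{Z_{\tau_w}(E)}{Z_{\tau_0}(E)}=1+a_1w+\cdots+a_nw^n
$$
has $|a_j|\geq 1/2$ for some $j$.

Consider $u(w)=\max\{\varphi^+_{\tau_w}(E)-t,\ t-\varphi^-_{\tau_w}(E)\}$. It is subharmonic by Lemma \ref{variation}, and $u(w)\leq 2|w|$. Since $Hp=0$ the phase of the skyscraper sheaves is constant along the orbit. We may take it to be $1$, and then $u\leq n$ by Lemma \ref{amplitude}. Applying the maximum principle on the annulus $\rho\leq|w|\leq M/2$, where $0<\rho<1$, gives
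$$
u(w)\leq 2\rho+n\,\frac{\log(1/\rho)}{\log(M/2\rho)}\qquad\textrm{for }|w|\leq 1.
$$
Fix $\kappa>0$ with $2^n(e^{2\pi\kappa}-1)<1/2$ and take $\rho=\kappa/4$. If $M$ exceeds a constant $R$ depending only on $n$ then $u\leq\kappa$ on the unit disc. In that case $f$ has no zeros there and $|\arg f|\leq\pi\kappa$. The Borel--Carath\'eodory inequality gives $|\log f|\leq 2\pi\kappa$ for $|w|\leq 1/2$, and Cauchy's estimates give $|a_j|\leq 2^j(e^{2\pi\kappa}-1)<1/2$ for all $j$. This is a contradiction, so $M\leq R$.
\end{proof}

\begin{proposition}
\label{flow}
There are constants $0<\epsilon_n\leq 1/(2\cdot 14^n)$ and $C\geq 1$, depending only on $n$, with the following property. If $\ell(\sigma)\leq\epsilon\leq\epsilon_n$ then there is a periodic orbit over $\im z\geq 0$ with $\sigma_0=\sigma$, and
$$
\ell(\sigma_z)\leq C\min\{\epsilon,\ 1/\im z\}.
$$
\end{proposition}
\begin{proof}
Set $K=4R$ and $B=2^{n+1}e(K+1)^n$, and choose $\delta_0>0$ so that
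$$
B\delta_0<1/16\qquad\textrm{and}\qquad(B+2B^2K)\delta_0\leq 1/2.
$$
We first show that if $\sigma$ is small and $\nu(\sigma)\leq\delta$, where $0<\delta\leq\delta_0$, then $\sigma$ extends to a periodic orbit of small stability conditions over $0\leq\im z\leq K/\delta$, along which $\nu\leq B\delta$.

Write $Z_z=Z_\sigma\circ e^{-zH}$. Fix $s\in[0,1]$ and lift the path which runs horizontally from $0$ to $s$ and then vertically to $s+iK/\delta$. Consider an initial segment of this path on which the lift exists and
\begin{equation}
\label{mass bound}
m_{\sigma_z}(E)\geq e^{-1}m_\sigma(E)\qquad\textrm{for all }E.
\end{equation}
Expanding the exponential, and using $|z|\delta\leq K+1$, we find that on this segment
$$
\left\|Z_z\circ H^j/j!\right\|_{\sigma_z}\leq e\sum_{k=j}^n\binom{k}{j}|z|^{k-j}\delta^k\leq B\delta^j.
$$
So $\nu(\sigma_z)\leq B\delta<1/16$, and $\sigma_z$ is small. In particular it is adapted. If $A$ is $\sigma_z$-semistable of phase $t$ then $A\otimes L\in\cat{P}_{\sigma_z}[t,t+1]$ by Lemma \ref{adapted}. Hence $\im(Z_z(e^H[A])/Z_z(A))\geq 0$, and so
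$$
\im\frac{Z_z(H[A])}{Z_z(A)}\geq-\sum_{j\geq 2}\nu(\sigma_z)^j\geq-2B^2\delta^2.
$$
On the vertical part of the path $\dot Z=-iZ_z\circ H$, so the left hand side is $\re(\dot Z(A)/Z_z(A))$. By Lemma \ref{variation} the logarithm of any mass therefore decreases by at most $2B^2K\delta$ along the vertical part, and by at most $B\delta$ along the horizontal part. Thus (\ref{mass bound}) holds on the segment with $e^{-1/2}$ in place of $e^{-1}$. The speed is bounded, so by completeness the lift extends beyond the segment, and (\ref{mass bound}) continues to hold for a short time. It follows that the whole path lifts, with $\nu\leq B\delta$.

These lifts are obtained by composing the flows of two smooth vector fields, so they form an orbit over the rectangle $0\leq\re z\leq 1$, $0\leq\im z\leq K/\delta$. By Lemma \ref{comparison} we have $\sigma_1=L\sigma_0$, and hence $\sigma_{1+it}=L\sigma_{it}$ for all $t$. So the orbit extends periodically to the strip, as claimed.

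By Lemma \ref{points} we can apply Proposition \ref{schwarz} to this orbit. At $z=iK/2\delta$ it gives
$$
\nu(\sigma_z)\leq 2R\delta/K=\delta/2.
$$
We can therefore repeat the construction from this point, with $\delta/2$ in place of $\delta$, and so on. The resulting orbits agree on their overlaps and form a periodic orbit of small stability conditions over $\im z\geq 0$, with $\nu\leq B\delta$. Proposition \ref{schwarz}, with $a=0$ and $b\to\infty$, shows that also $\nu(\sigma_z)\leq R/\im z$. By Lemma \ref{comparison} we may take $\delta=C_1\epsilon$ once $\epsilon_n$ is small enough, and $\ell(\sigma_z)\leq 4\nu(\sigma_z)$. The result follows.
\end{proof}

For $\sigma\in T(\epsilon_n)$ we write $\sigma_z$ for this orbit. It depends continuously on $\sigma$. For $0<\epsilon\leq\epsilon_n$ define the \defn{cusp} to be
$$
N(\epsilon)=\{\sigma\in T(\epsilon)\ |\ \sigma_z\in T(\epsilon)\textrm{ whenever }\im z\geq 0\}.
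$$
We also need coordinates on the affine space $V_1=\{W\in V\ |\ W(p)=-1\}$. Let $c\in\Lambda\otimes\Q$ be the class of the structure sheaf of a curve divided by its degree, so that $Hc=p$. For $W\in V_1$ we have $W(e^{-zH}c)=W(c)+z$. So if $V_0\cong\C^{r-2}$ is the affine subspace of $V_1$ on which $W(c)=0$ then
\begin{equation}
\label{coordinates}
\C\times V_0\to V_1,\qquad(z,w)\mapsto w\circ e^{-zH}
\end{equation}
is biholomorphic.

\begin{theorem}
\label{cusp theorem}
Let $L$ be an ample and globally generated line bundle on a smooth complex projective variety $X$ of dimension $n$. Let $\epsilon_n$ and $C$ be the constants of Proposition \ref{flow}, and let $0<\epsilon\leq\epsilon_n$. Then $N(\epsilon)$ is open,
$$
T(\epsilon/C)\subset N(\epsilon)\subset T(\epsilon),
$$
and there is an upper semicontinuous function $\Phi:V_0\to\R$ such that the central charge and the $\C$ action induce a biholomorphism
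$$
N(\epsilon)\cong\C\times\{(z,w)\in\C\times V_0\ |\ \im z>\Phi(w)\}.
$$
In particular $N(\epsilon)$ is contractible. All $\epsilon_n$-thin stability conditions lie in a single component $\stabd{X}$ of $\stab{X}$, which does not depend on $L$.
\end{theorem}
\begin{proof}
The inclusions follow from Proposition \ref{flow}, and $N(\epsilon)$ is non-empty by Corollary \ref{other bundles}. By periodicity and the bound $\ell(\sigma_z)\leq C/\im z$, the condition defining $N(\epsilon)$ need only be checked for $z$ in a fixed compact rectangle. So $N(\epsilon)$ is open. It is invariant under $\C$, so by Lemma \ref{points} it is isomorphic to $\C\times N_1$, where $N_1$ is the subset on which $Z(p)=-1$ and the skyscraper sheaves have phase $1$. By Theorem \ref{uniqueness theorem} the central charge identifies $N_1$ with an open subset $U\subset V_1$.

If $\sigma\in N_1$ then $\sigma_z\in N_1$ whenever $\im z\geq 0$. Hence in the coordinates (\ref{coordinates}) the set $U$ has the form $\{\im z>\Phi(w)\}$ for some $\Phi:V_0\to[-\infty,\infty]$, which is upper semicontinuous because $U$ is open. We must show that $\Phi$ is finite.

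Suppose $\Phi(w)=-\infty$, and let $\sigma\in N_1$ have central charge $w$. For each $t>0$ we can write $\sigma=\tau_{it}$, where $\tau\in N_1$ has coordinates $(-it,w)$. So $\ell(\sigma)\leq C/t$ for all $t$, and $L\sigma=\sigma$. This is impossible because their central charges differ on $c$.

Next let $w\in V_0$ be arbitrary, and choose any $\sigma\in N_1$. By Proposition \ref{rank zero} we can write $w=Z_\sigma+Z_\sigma\circ\xi$ with $\xi$ of rank zero. Multiplication by $\xi$ commutes with $H$, so for large $t$
$$
\|w\circ e^{-itH}-Z_{\sigma_{it}}\|_{\sigma_{it}}=\|Z_{\sigma_{it}}\circ\xi\|_{\sigma_{it}}\leq C_\xi C/t.
$$
By Lemma \ref{deformation} there is then a stability condition $\tau$ with central charge $w\circ e^{-itH}$ and $d(\tau,\sigma_{it})\leq 2C_\xi C/t$. It satisfies $\ell(\tau)\leq(1+4C_\xi)C/t$, so it is in $T(\epsilon/C)\subset N(\epsilon)$ when $t$ is large. The $\tau$-phase of the skyscraper sheaves is an odd integer close to $1$, so $\tau\in N_1$. Hence $\Phi(w)<\infty$.

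By a partition of unity there is a continuous function on $V_0$ which is everywhere greater than $\Phi$. It gives a section of $U\to V_0$, onto which $U$ deformation retracts along the convex fibres. So $N(\epsilon)$ is contractible. Any $\sigma\in T(\epsilon_n)$ is joined to $N(\epsilon)$ by the path $\sigma_{it}$, so $T(\epsilon_n)$ lies in a single component. By Corollary \ref{other bundles} the sets $T(\epsilon_n)$ for any two choices of $L$ intersect.
\end{proof}

The component $\stabd{X}$ contains the stability conditions of Theorem \ref{Li theorem} for small $\epsilon$, so it is the distinguished component studied in \cite{LLL,Cheng}. That these stability conditions have the support property for the whole of $\Lambda$ was first shown by Cheng \cite{Cheng}.

In mirror symmetry a large volume limit is usually described as a family of geometric stability conditions with central charges
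$$
-\int_Xe^{-zc_1(L)}\,\Gamma\,\mathrm{ch}(E),
$$
for some class $\Gamma=1+\cdots$, and with monodromy $-\otimes L$. Such a family is automatically thin, and so it is unique.

\begin{theorem}
\label{limit theorem}
Let $W\in V$ satisfy $W(p)=-1$. For $t\gg 0$ there is a periodic orbit over $\im z>t$ with central charges $W\circ e^{-zH}$, in which the skyscraper sheaves are stable of phase $1$. Any periodic orbit over a half-plane $\im z>t'$ with these central charges, in which the skyscraper sheaves are semistable of phase $1$, agrees with this one where both are defined and lies in $\stabd{X}$.
\end{theorem}
\begin{proof}
Theorem \ref{cusp theorem} provides an orbit $\sigma_z$ in $N(\epsilon_n)$ with these central charges. It is periodic by Proposition \ref{flow}, and the skyscraper sheaves are stable by Proposition \ref{systole}. Let $\tau_z$ be any orbit as in the statement. By Proposition \ref{schwarz} we have $\nu(\tau_z)\leq R/(\im z-t')$, and so by Lemma \ref{variation}
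$$
\ell(\tau_z)=d(\tau_z,\tau_{z+1})\leq R/(\im z-t').
$$
Hence $\tau_z$ is adapted for $\im z\gg 0$, and there $\tau_z=\sigma_z$ by Theorem \ref{uniqueness theorem}. Two orbits over a half-plane which agree at one point are equal.
\end{proof}

\begin{remark}
We have made no attempt to optimise $\epsilon_n$. Theorem \ref{uniqueness theorem} applies to all adapted stability conditions, but we do not know whether they all lie in $\stabd{X}$.
\end{remark}

\section{Examples}
\label{examples}

Let $X$ be a curve of genus $\geq 1$. Then $\stab{X}/\C$ is the upper half-plane \cite{Macri}, and we may take $z$ to correspond to the central charge $-\deg+z\deg(L)\,\mathrm{rank}$. Tensoring by $L$ sends $z$ to $z+1$, which composes the central charge with the shear $(x,y)\mapsto(x+y/\im z,\ y)$ of $\R^2$. The formula for the metric in \cite[\S4]{Woolf} shows that $\ell$ is a decreasing function of $\im z$ alone. So $T(\epsilon)=N(\epsilon)$ is the product of $\C$ with a horoball. For an elliptic curve the images of this horoball under autoequivalences are the familiar disjoint horoballs at the rational points of the boundary. Corollary \ref{disjoint} below extends this picture to all varieties.

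Let $X$ be a threefold of Picard rank one on which the double tilt construction of \cite{BMT,BMS} gives stability conditions for all $B$-fields and all large volumes. These vary continuously, the skyscraper sheaves are stable of phase $1$, and tensoring by $L$ translates the $B$-field. By Theorem \ref{limit theorem} they lie in the same component as Li's stability conditions. They also coincide with the output of any other construction having these three properties and the same central charges. Compare \cite{CF}.

Let $X$ be a general quintic threefold. Ouchi and Yoshida \cite{OY} show that the geometric stability conditions meet at least $2^{2875}-1$ components of $\stab{X}$. By Theorem \ref{limit theorem} exactly one component contains a large volume limit. By Theorem \ref{cusp theorem} tensoring by $\O(1)$ moves every point of every other component a distance at least $\epsilon_3$. So thinness cannot be replaced by stability of the skyscraper sheaves in the last statement of that theorem.

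\section{Equivalences and components}
\label{equivalences}

The \defn{translation length} of an autoequivalence $\Psi$ on a component $\Sigma$ is the infimum of $d(\sigma,\Psi\sigma)$ over $\sigma\in\Sigma$. We do not assume that $\Psi$ preserves $\Sigma$. All equivalences are exact and $\C$-linear, and we recall that derived equivalent varieties have the same dimension.

\begin{corollary}
\label{parabolic}
Every line bundle has translation length zero on $\stabd{X}$. An ample and globally generated line bundle has translation length at least $\epsilon_n$ on every other component of $\stab{X}$.
\end{corollary}
\begin{proof}
Combine Corollary \ref{other bundles} with the last statement of Theorem \ref{cusp theorem}.
\end{proof}

Equivalences need not preserve the distinguished component \cite{Nordskova,OY}. The metric detects those which do.

\begin{corollary}
Let $\Psi:D(X)\to D(Y)$ be an equivalence, where $Y$ is smooth and projective. The translation length of $\Psi\circ(-\otimes L)\circ\Psi^{-1}$ on $\stabd{Y}$ is zero if $\Psi$ takes $\stabd{X}$ to $\stabd{Y}$, and is at least $\epsilon_n$ otherwise.
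\end{corollary}
\begin{proof}
It is the translation length of $L$ on the component $\Psi^{-1}\stabd{Y}$ of $\stab{X}$.
\end{proof}

Finally we show that a single thin stability condition determines the variety.

\begin{corollary}
\label{disjoint}
Let $\Psi:D(X)\to D(Y)$ be an equivalence, where $Y$ is smooth and projective. Suppose that $\sigma$ and $\Psi\sigma$ are both $\epsilon_n$-thin, with respect to some ample and globally generated line bundles on $X$ and $Y$. Then $\Psi\cong M\otimes f_*(-)[k]$ for an isomorphism $f:X\to Y$, a line bundle $M$ on $Y$ and an integer $k$.
\end{corollary}
\begin{proof}
The equivalence takes objects of least $\sigma$-mass to objects of least $\Psi\sigma$-mass. By Proposition \ref{systole} it therefore takes each $\O_x$ to a shift $\O_y[k]$ of a skyscraper sheaf. The integer $k$ is independent of $x$, because on each variety the skyscraper sheaves have a common phase. An equivalence which takes skyscraper sheaves to skyscraper sheaves is the composite of an isomorphism and a line bundle twist \cite[Corollary 5.23]{Huybrechts}.
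\end{proof}

Thus two points of the cusp are related by an autoequivalence only if they are related by an element of $\Z\times(\mathrm{Aut}(X)\ltimes\mathrm{Pic}(X))$. Moreover non-isomorphic Fourier--Mukai partners of $X$ give disjoint cusps in the quotient of $\stab{X}$ by the group of autoequivalences. For K3 surfaces the relation between Fourier--Mukai partners and cusps was studied by Hartmann \cite{Hartmann}.

\end{document}
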